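\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\bH}{\overline H}

\title{The collision problem for rigid bodies of general shape\\ in a two-dimensional viscous fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider finitely many rigid bodies moving freely in a bounded planar container, filled with an incompressible Navier--Stokes fluid, under no-slip conditions and a square integrable force. First, we prove that if the boundaries are of class $C^{2,1}$, no collision takes place in finite time, so that strong solutions are global. No symmetry, convexity or smallness is assumed. The main tool is a Moreau--Yosida regularization of the Dirichlet integral, whose parameter is driven by the dissipation in the gaps. Next, we return to the case of one $C^{1,\alpha}$ body near a flat wall. For a vertical fall, G\'erard-Varet and Hillairet found the threshold $\alpha=1/2$. We show that for unrestricted motions and square integrable forces, collision is possible exactly when $\alpha<1$.
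\end{abstract}

\section{Introduction}

Whether particles carried by a viscous liquid can touch each other is a basic question in the modelling of suspensions. In two dimensions, it is also the only obstruction to the global existence of strong solutions. The standard model, for $N$ homogeneous bodies in a bounded domain $\Omega\subset\R^2$, consists of the following equations.
\begin{description}
\item[i)] Each body $S^i(t)$, $1\le i\le N$, is the closure of a bounded connected domain, with center of mass $x^i(t)$. It moves with the rigid velocity $u^i=\dot x^i+\omega^i(x-x^i)^\perp$.
\item[ii)] In $F(t)=\Omega\setminus\bigcup_iS^i(t)$, the velocity $u$ and the pressure $\pi$ solve
\begin{equation}\label{NS}
\overline\rho\,(\pa_tu+u\cdot\na u)-\mu\Delta u+\na\pi=\overline\rho f,\qquad \operatorname{div}u=0 .
\end{equation}
\item[iii)] The fluid does not slip: $u=0$ on $\pa\Omega$ and $u=u^i$ on $\pa S^i(t)$.
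\item[iv)] With $\mathbb T=2\mu D(u)-\pi\,\mathrm{Id}$, and $n$ the normal pointing out of the body,
\begin{equation}\label{Newton}
\begin{aligned}
m^i\ddot x^i&=\int_{\pa S^i}\mathbb Tn+\int_{S^i}\overline\rho^if,\\
J^i\dot\omega^i&=\int_{\pa S^i}(x-x^i)^\perp\cdot\mathbb Tn+\int_{S^i}(x-x^i)^\perp\cdot\overline\rho^if .
\end{aligned}
\end{equation}
\end{description}
The viscosity $\mu$ and the densities $\overline\rho,\overline\rho^i$ are arbitrary positive constants, and $m^i,J^i$ are the corresponding masses and moments of inertia.

\medskip
Lubrication theory suggests that smooth bodies obeying these equations never meet. To our knowledge, this has only been proved for special geometries. Hesla \cite{He} and Hillairet \cite{Hi} treated a disk close to a wall, and Sabbagh \cite{Sa} several disks in the plane. Bonheure, Hillairet, Patriarca and Sperone \cite{BHPS} treated an ellipse in a channel, which may rotate and translate across the channel. G\'erard-Varet and Hillairet \cite{GH} considered a body with a tip $x_2=|x_1|^{1+\alpha}$, in vertical translation above a flat wall. They showed that gravity brings it to the wall in finite time if and only if $\alpha<1/2$. In three dimensions, there are no-collision results for balls \cite{HT1,HS}, but smooth boundaries do not exclude grazing collisions \cite{HT2}.

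\medskip
{\em Our purpose is to remove the restrictions on the shapes, the number and the motion of the bodies.} Roughly, we obtain the following.
\begin{enumerate}
\item {\em Smooth bodies of any shape touch neither each other nor the container.}
\item {\em For a $C^{1,\alpha}$ body that is free to slide along a flat wall, the critical exponent is $\alpha=1$.}
\end{enumerate}

We first recall the Cauchy theory. The connected components of $\R^2\setminus\Omega$ will be called {\em walls}. Walls and bodies are the {\em obstacles}; we denote them all by $S^i(t)$, with $i$ in a finite set. Let $\delta(t)$ be the least distance between two distinct obstacles. We extend $u$ by $u^i$ in the bodies and by $0$ in the walls. The density $\rho$ equals $\overline\rho^i$ in the $i$-th body and $\overline\rho$ elsewhere. Let $V(t)$ be the space of divergence-free fields in $H^1(\R^2)$ that vanish on the walls and are rigid on each body. Then \eqref{NS}--\eqref{Newton} take the form
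\begin{equation}\label{var}
\int\rho\,(\pa_tu+u\cdot\na u)\cdot w+\mu\int\na u:\na w=\int\rho f\cdot w,\qquad\forall\,w\in V(t).
\end{equation}

\begin{definition}
A {\em strong solution} on $[0,T_*)$ consists of a field $u(t)\in V(t)$ and of bodies transported by $u$, such that $\delta>0$ on $[0,T_*)$, \eqref{var} holds for almost every $t$, and for all $T<T_*$ and all finite $\tau$,
$$u\in L^\infty(0,T;H^1_0(\Omega))\cap L^2(0,T;W^{1,\tau}(\Omega)),\qquad\pa_tu\in L^2(0,T;L^2(\Omega)).$$
\end{definition}

Assume that the boundaries are $C^{1,\alpha}$, $0<\alpha\le1$, and that
\begin{equation}\label{data}
\delta(0)>0,\qquad u(0)\in V(0),\qquad f\in L^2_{loc}([0,\infty);L^2(\Omega)).
\end{equation}
Then there is a strong solution for which either $T_*=\infty$, or $\delta(t)\to0$ as $t\to T_*$. It is unique if $f\in L^2_{loc}([0,\infty);W^{1,\infty}(\Omega))$. See Desjardins and Esteban \cite{DE} and Takahashi \cite{Ta} for $\alpha=1$, and \cite[Theorem 1 and Section 3]{GH} for all $\alpha$. Weak solutions exist whether or not collisions occur \cite{SST,Fe}, but their uniqueness is only known before the first one \cite{GS}.

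We write $\|\cdot\|$ for the norm of $L^2(\R^2)$. If $T_*<\infty$, the choice $w=u$ in \eqref{var} gives
\begin{equation}\label{energy}
\sup_{t<T_*}\|u(t)\|^2+\int_0^{T_*}\|\na u\|^2\,dt<\infty .
\end{equation}
Hence the rigid velocities are bounded, and the obstacles have limit positions $S^i_*$ with disjoint interiors. A point common to two of the sets $S^i_*$ is a {\em contact point}. We speak of a {\em collision} if there is at least one. Our main result is the following.

\begin{theorem}\label{th1}{\bf (No collision for general shapes)}

Assume \eqref{data}, and that all boundaries are of class $C^{1,1}$.
\begin{description}
\item[i)] If the boundaries are moreover piecewise $C^{2,1}$, no strong solution has a collision in finite time. In particular, there is a strong solution on $[0,\infty)$.
\item[ii)] In general, if a strong solution has a collision at $T_*<\infty$, there is a contact point $z$ at which all three of the following properties fail:
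\begin{description}
\item[(a)] both boundaries are piecewise $C^{2,1}$ near $z$;
\item[(b)] both obstacles are convex near $z$;
\item[(c)] one of the two boundaries is straight near $z$.
\end{description}
\end{description}
\end{theorem}

Here, piecewise $C^{2,1}$ means made of finitely many closed $C^{2,1}$ arcs. Point i) is a special case of ii). It covers simultaneous contacts, contacts along arcs, and chains of bodies enclosing pockets of fluid.

The proofs in \cite{Hi,GH,BHPS} rest on an explicit test field for which the viscous term is, up to a remainder, the time derivative of a function that blows up at contact. We do not use such a field. Instead, we compare $u$ with fields for which the bodies about to touch are locked together. The comparison is made through the quantity
$$K(t)=\min_{v\ \mathrm{locked}}\Big\{\mu\|\na v\|^2+\frac1{A\,s(t)^2}\int\rho\,|u-v|^2\Big\},$$
where $A$ is a constant and $s(t)$ is the integral over $(t,T_*)$ of the square root of the dissipation in the gaps. We show that $K$ obeys the same differential inequality as the enstrophy of a plane flow, and that the dissipative term in this inequality controls $|\dot s/s|^2$. This prevents $s$ from vanishing.

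Regularization by minimization goes back to Moreau \cite{Mo}. That bodies in contact have no relative velocity was observed by San Mart\'\i n, Starovoitov and Tucsnak \cite{SST}. The bounds \eqref{point} below on relative velocities are of the type found by Starovoitov \cite{St}, and refined by Filippas and Tersenov \cite{FT}, who deduced a conditional no-collision result for a rotating body.

\medskip
Our second result determines the regularity that is needed in case (c).

\begin{theorem}\label{th2}{\bf (Critical regularity near a flat wall)}

Let $\Omega$ be smooth, with an open segment $\Sigma$ in its boundary. Let $N=1$ and $0<\alpha\le1$. The following statements are equivalent.
\begin{description}
\item[i)] There are a $C^{1,\alpha}$ body, data satisfying \eqref{data}, and a strong solution with a collision in finite time, whose contact points all lie in $\Sigma$.
\item[ii)] $\alpha<1$.
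\end{description}
If $\alpha<1$, one can arrange that the body is convex and does not rotate, and that $\|f(t)\|$ is bounded and tends to $0$ at the collision time.
\end{theorem}

The colliding body has an asymmetric tip. As it slides, it is sucked towards the wall, like a slider bearing run backwards. This mechanism is absent from the vertical fall of \cite{GH}. Starovoitov \cite{St} obtained a collision between smooth boundaries with a force in $L^2(0,T;H^{-1}(\Omega))$, so the class of forces in Theorem \ref{th1} cannot be enlarged to that space.

We leave three points open. We have no explicit lower bound on $\delta(t)$. We do not treat $C^{1,1}$ contacts that satisfy none of (a), (b), (c). Finally, we do not know if gravity alone can produce a collision when $1/2\le\alpha<1$.

\medskip
Section \ref{sec2} describes the geometry and the relative velocities near a contact point. Section \ref{sec3} gives estimates for the Stokes system that are uniform as the gaps close. Theorems \ref{th1} and \ref{th2} are proved in Sections \ref{sec4} and \ref{sec5}. A lubrication computation is deferred to the appendix.

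\section{Estimates near a contact point}\label{sec2}

In Sections \ref{sec2}--\ref{sec4} we argue by contradiction. {\em We assume that the boundaries are $C^{1,1}$, that $T_*<\infty$, that the set $Z$ of contact points is not empty, and that each $z\in Z$ satisfies (a), (b) or (c).} We work on an interval $[t_1,T_*)$, and move $t_1$ closer to $T_*$ finitely many times. Constants $c,C>0$ may depend on the solution, but not on $t$.

\subsection{Stream functions and local coordinates}

Let $\na^\perp=(-\pa_2,\pa_1)$. The rigid fields are the $\na^\perp P$ with $P$ in
$$\cP:=\operatorname{span}\{1,\ x_1,\ x_2,\ |x|^2\}.$$
We fix a norm $|P|$ on this space. Let $X(t)$ be the set of compactly supported $\phi\in H^2(\R^2)$ that coincide on each $S^i(t)$ with some $P^i[\phi]\in\cP$, this polynomial being constant when $S^i$ is a wall. Then $\na^\perp$ is a bijection from $X(t)$ onto $V(t)$, and
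$$\|\phi\|_{H^2}+\sum_i|P^i[\phi]|\le C\|\na^2\phi\|=C\|\na\na^\perp\phi\| .$$
We write $u=\na^\perp\psi$. Since $u$ is continuous in time with values in $L^2$, the $P^i[\psi]$ are continuous on $[0,T_*)$.

Let $z\in S^i_*\cap S^j_*$. The two obstacles have opposite normals at $z$, and no third obstacle contains $z$. We use direct orthonormal coordinates {\em moving with $S^j$}, which at time $T_*$ have origin $z$ and first axis along the common tangent. For $a$ small and $t_1$ close to $T_*$, the only obstacles in $(-2a,2a)^2$ are
$$S^j=\{x_2\le g(x_1)\},\qquad S^i=\{x_2\ge\gamma(t,x_1)\},$$
where $|g|,|\gamma|\le a/8$, and $g$, $\gamma(t,\cdot)$ are bounded in $C^{1,1}$. The width $H:=\gamma-g$ is positive for $t<T_*$. We set $H_*=H(T_*,\cdot)$, and use primes for $x_1$-derivatives. Since $H\ge0$ and $|H''|\le C$, Taylor's formula gives
\begin{equation}\label{glaeser}
|H'|\le C\sqrt H\quad\text{on }[-a,a].
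\end{equation}

In this frame, $S^i$ moves with velocity $\na^\perp P$, where $P:=P^i[\psi]-P^j[\psi]$. Setting $p(t,x_1):=P(x_1,\gamma(t,x_1))$, we get
\begin{equation}\label{kin}
\pa_tH=\pa_t\gamma=\pa_1P+\gamma'\pa_2P=p' .
\end{equation}
The dissipation in the gap is measured by
$$d_z(t)^2:=\int_{-a}^a\Big(\frac{p^2}{H^3}+\frac{|\na P(x_1,\gamma)|^2}{H}\Big)dx_1 .$$
Indeed,
\begin{equation}\label{fibre}
d_z\le C\|\na^2\phi\|\quad\text{for all }\phi\in X(t)\text{ such that }P^i[\phi]-P^j[\phi]=P .
\end{equation}
To see this, note that $\phi-P^j[\phi]$ vanishes on $S^j$ and equals $P$ on $S^i$. Then integrate its second derivatives along vertical segments and use the Cauchy--Schwarz inequality. The same proof works if the graph of $\gamma$ is replaced by any graph lying in $S^i(t)\cap(-a,a)^2$. In particular, $d_z\le C\|\na u\|$.

The next lemma turns this integral bound into pointwise ones.

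\begin{lemma}\label{arc}
Let $J$ be an interval of length $L$, and $\gamma$ a function with $|\gamma'|+|\gamma''|\le M$ on $J$. Let $P\in\cP$ and $p=P(\cdot,\gamma)$. Assume that $L\le L_0(M)$, $0<\eta\le M'L^2$ and
$$\int_J\big(\eta^{-2}p^2+|\na P(x_1,\gamma)|^2\big)dx_1\le LB^2 .$$
Then, on $J$, with $k=2$ and $C=C(M,M')$,
$$|\na P(x_1,\gamma)|+|\na^2P|\le CB,\qquad|p|+L|p'|\le C(\eta+L^k)B .$$
If moreover $|\gamma'''|\le M$, one can take $k=3$.
\end{lemma}

{\bf Proof of the lemma.} Write $\na^2P=\omega\,\mathrm{Id}$ and $U=\sup_J|\na P(x_1,\gamma)|$. Then $U\le B+C(M)L|\omega|$, and
$$p''=\omega(1+\gamma'^2)+\gamma''\,\pa_2P(x_1,\gamma).$$
We integrate this identity against a function $\beta\in C^\infty_c(J)$ with $\beta\ge0$, $\int\beta=1$ and $\|\beta''\|_{L^2}\le CL^{-5/2}$. This gives $|\omega|\le C\eta L^{-2}B+MU$. For $L\le L_0(M)$, the two inequalities yield $U+|\omega|\le CB$. Hence $|p^{(k)}|\le CB$ in both cases. We conclude with the interpolation inequality
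$$\sup_J\,(|p|+L|p'|)\le C\big(L^{-1/2}\|p\|_{L^2(J)}+L^k\|p^{(k)}\|_{L^\infty(J)}\big).\qquad\Box$$

Given $|x_1|\le a/2$, we apply the lemma on the interval of center $x_1$ and length $L=c\sqrt{H(t,x_1)}$. By \eqref{glaeser}, the width is at most $\eta=CH(t,x_1)$ there, so we can take $B=(\eta/L)^{1/2}d_z$. We find, with $H=H(t,x_1)$,
\begin{equation}\label{point}
|P|\le CH^{1/4}d_z,\qquad|p'(t,x_1)|\le CH^{3/4}d_z,\qquad|p(t,x_1)|\le CH^{5/4}d_z .
\end{equation}

\subsection{The order of contact}

The energy bound alone excludes very flat contacts.

\begin{proposition}\label{order}
At each $z\in Z$, one has $H_*(x_1)\ge c\,x_1^4$ for small $|x_1|$.
\end{proposition}

{\bf Proof of the proposition.} We consider $x_1>0$; the other side is identical.

\medskip
{\em Cases (a) and (b).} We show that $H_*(x_1)\ge x_1^3$ for small $x_1$. If not, $H_*(3L)\le27L^3$ along a sequence $L\to0$. In case (a), this forces $H_*''(0^+)=0$, and we set $\tilde\gamma=\gamma(T_*,\cdot)$. In case (b), we let $\tilde\gamma$ be the affine function that agrees with $\gamma(T_*,\cdot)$ at $0$ and $3L$; then $\tilde\gamma-g$ is convex. In both cases, the graph $\Gamma$ of $\tilde\gamma$ over $[0,3L]$ lies in $S^i_*$, it is bounded in $C^{2,1}$ uniformly in $L$, and
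$$\tilde\gamma-g\le C_0L^3\quad\text{on }[0,3L].$$

We let $\Gamma$ move with $S^i$. This gives graphs $\Gamma(t)$ of functions $\tilde\gamma(t,\cdot)$, still bounded in $C^{2,1}$. Let $[t_L,T_*]$ be the largest interval in $[t_1,T_*]$ on which each point of $\Gamma(t)$ is within distance $L$ of its final position, and $\tilde\gamma(t,\cdot)-g\le2C_0L^3$ on $J=[L,2L]$. For such times, we use \eqref{kin} and \eqref{fibre} for $\tilde\gamma$, and Lemma \ref{arc} with $k=3$, $\eta=2C_0L^3$ and $B=CL\|\na u\|$. We obtain
$$|\na P|\le CL\|\na u\|\ \text{ on }\Gamma(t),\qquad|\pa_t\tilde\gamma|\le CL^3\|\na u\|\ \text{ on }J .$$
Choose $t_1$, independently of $L$, so that $\int_{t_1}^{T_*}\|\na u\|$ is small. Then both conditions defining $t_L$ hold strictly on $[t_L,T_*]$, so $t_L=t_1$. Thus $H(t_1,L)\le2C_0L^3$. Letting $L\to0$ gives $H(t_1,0)=0$, which is false.

\medskip
{\em Case (c).} We label the obstacles so that $g=0$. For small $L>0$, let $y(t)$ and $\tilde y(t)$ be the material points of $\pa S^i$ whose final positions are $(0,0)$ and $(L,H_*(L))$. For $t_1$ close to $T_*$, independently of $L$, they stay in $\{|x_1|\le a/2\}$ and $\tilde y_1-y_1\ge L/2$. The function $\eta=y_2+\tilde y_2$ satisfies $\dot\eta=\pa_1P(y)+\pa_1P(\tilde y)$. As $P$ is quadratic,
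$$2\big(P(\tilde y)-P(y)\big)=\big(\na P(y)+\na P(\tilde y)\big)\cdot(\tilde y-y),$$
that is,
$$(\tilde y_1-y_1)\,\dot\eta=2P(\tilde y)-2P(y)-\big(\pa_2P(y)+\pa_2P(\tilde y)\big)(\tilde y_2-y_2).$$
By \eqref{point}, $|\dot\eta|\le CL^{-1}\eta^{5/4}\|\na u\|$. Hence $\eta(t)^{-1/4}\le y_2(t_1)^{-1/4}+C/L$. Since $y_2(t_1)>0$ does not depend on $L$, we get $H_*(L)=\eta(T_*)\ge cL^4$. \hfill$\Box$

\medskip
It follows that the compact set $Z$ is discrete, hence finite. We decrease $a$ so that the squares $(-2a,2a)^2$ attached to the points of $Z$ are disjoint, and $H_*\ge cx_1^4$ in each of them. When needed, we write $H_z,P_z,p_z$ for the objects attached to $z$.

\subsection{A measure of the distance to collision}

We define
$$d(t):=\sum_{z\in Z}d_z(t),\qquad s(t):=\int_t^{T_*}d(t')\,dt' .$$
The function $d$ is continuous on $[t_1,T_*)$ and bounded by $C\|\na u\|$. So $s$ is $C^1$ and {\em $s(t)\to0$ as $t\to T_*$}. We may assume $s\le1$.

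\begin{proposition}\label{scale}
For all $t\in[t_1,T_*)$ and $z\in Z$, one has $s(t)>0$ and
$$|P_z|^2+\int_{-a}^a\frac{p_z^2}{H_z}\,dx_1\le Cs^2d^2 .$$
\end{proposition}

{\bf Proof of the proposition.} By \eqref{kin} and \eqref{point}, $|\pa_tH(t,0)|\le CH(t,0)^{3/4}d$. Since $H_*(0)=0$, this gives $0<H(t,0)\le Cs(t)^4$. Using \eqref{point} at $x_1=0$, we deduce
$$|P|\le Csd,\qquad|p'(t,0)|\le Cs^3d,\qquad|p(t,0)|\le Cs^5d .$$
As $|p'|+|p''|\le C|P|$ on $[-a,a]$, Taylor's formula and \eqref{kin} give
$$|p|\le Csd\,(s^4+x_1^2),\qquad|H-H_*|\le C\int_t^{T_*}sd\le Cs^2 .$$
On the set $\{H\le s\}$, we have $p^2/H\le s^2p^2/H^3$, whose integral is at most $s^2d^2$. On the set $\{H>s\}$, Proposition \ref{order} gives $s^8+x_1^4\le s+CH_*\le CH$, so that $p^2/H\le Cs^2d^2$. \hfill$\Box$

\section{Uniform regularity properties for locked bodies}\label{sec3}

We begin with some notation. Let $Q_z$ be the moving square $(-a,a)^2$ attached to $z$, and $N_z=Q_z\cap F(t)$ the corresponding neck. We set
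$$\bH(t,x)=H_z(t,x_1)\ \text{ in }N_z,\qquad\bH=1\ \text{ outside the necks}.$$
For $t_1$ close to $T_*$, we have $H_z\ge c$ when $|x_1|\ge a/4$. Away from $Z$, distinct obstacles remain uniformly separated. Hence there is $c_0>0$ with the following property: for $x\in F(t)$, the disk $D(x,4c_0\bH(x))$ meets at most one obstacle, whose boundary is a graph there, and $\bH$ is comparable to $\bH(x)$ in the fluid part of this disk.

We shall use cut-off functions $\chi^k(t,\cdot)\in W^{2,\infty}(\R^2)$, equal to $1$ near $S^k(t)$ and to $0$ near the other obstacles, such that
\begin{equation}\label{chi}
|\chi^k|+\bH|\na\chi^k|+\bH^2|\na^2\chi^k|\le C .
\end{equation}
To build them, fix a smooth function $\zeta$ equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$. In $Q_z$, for $z\in S^i_*\cap S^j_*$, let $\chi^i_z=\zeta((x_2-g)/H)$, $\chi^j_z=1-\chi^i_z$, and $\chi^k_z=0$ for the other $k$. Let $\beta_z\in C^\infty_c(Q_z)$ equal $1$ on $\frac12Q_z$. Let $\chi^k_*$ be a fixed smooth function, equal to $1$ near $S^k_*$ and supported in a small enough neighborhood of it. We take
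$$\chi^k=\Big(1-\sum_z\beta_z\Big)\chi^k_*+\sum_z\beta_z\chi^k_z .$$

Let $X_0(t)$ be the set of $\phi\in X(t)$ that vanish on all obstacles. For such $\phi$, Poincar\'e's inequality on the vertical segments of a neck reads
\begin{equation}\label{poinc}
\int_g^\gamma\big(H^{-4}\phi^2+H^{-2}|\na\phi|^2\big)dx_2\le C\int_g^\gamma|\na^2\phi|^2dx_2 .
\end{equation}
Together with Poincar\'e's inequality in $\Omega$, it gives
\begin{equation}\label{poinc2}
\|\bH^{-1-k}\na\phi\|\le C\|\bH^{-k}\na^2\phi\|,\qquad k=0,1 .
\end{equation}

We call {\em clusters} the connected components of $\bigcup_iS^i_*$. The space of {\em locked} stream functions is
$$Y(t):=\{\phi\in X(t):\ P^i[\phi]=P^j[\phi]\text{ whenever }S^i_*,S^j_*\text{ are in the same cluster}\}.$$
The constant terms of the polynomials are included in this condition, so there is no relative flux through the necks.

For each bounded cluster $\cC$, fix $\theta_\cC\in C^\infty_c(\R^2)$ equal to $1$ near $\cC$ and to $0$ near the other clusters. Let $Y_1$ be the space of sums $\sum\theta_\cC P_\cC$, where $P_\cC\in\cP$ is constant if $\cC$ contains a wall. It is a finite dimensional space of smooth functions, {\em independent of $t$}. For $t_1$ close to $T_*$, we have $Y(t)=Y_1\oplus X_0(t)$. We write accordingly
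\begin{equation}\label{split}
\phi=\Pi+\phi_0,\qquad\|\Pi\|_{C^4}+\|\na^2\phi_0\|\le C\|\na^2\phi\| .
\end{equation}

\begin{proposition}\label{stokes}
Let $G\in L^2(\R^2)$ and $\phi\in Y(t)$. Assume that the linear form
$$R(\varphi):=\mu\int\na^2\phi:\na^2\varphi-\int G\cdot\na^\perp\varphi$$
vanishes on $Y(t)$. Then
\begin{align}
\|\na^2\phi\|+\|\bH^{-1}\na^2\phi_0\|&\le C\|G\|,\label{S1}\\
\|\na^2\phi\|_{L^4}^2&\le C\|\na^2\phi\|\,\|G\|,\label{S2}\\
|R(\varphi)|&\le Cs\,\|G\|\,\|\na^2\varphi\|,\qquad\forall\,\varphi\in\psi(t)+Y(t).\label{S3}
\end{align}
\end{proposition}

{\bf Proof of the proposition.} The identity $R(\phi)=0$ gives $\|\na^2\phi\|\le C\|G\|$. Integrating by parts, we have for all $\varphi\in H^2(\R^2)$
\begin{equation}\label{R0}
R(\varphi)=\mu\int\na^2\phi_0:\na^2\varphi-\int G_0\cdot\na^\perp\varphi,\qquad G_0:=G+\mu\na^\perp\Delta\Pi,
\end{equation}
and $\|G_0\|\le C\|G\|$.

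\medskip
{\em Step 1: Weighted estimate.} Fix a neck $N_z$. Let $m(x_1)=\vartheta(x_1)H^{-2}$, where $\vartheta\in C^\infty_c(-a,a)$ is nonnegative and equals $1$ on $[-a/2,a/2]$. By \eqref{glaeser},
$$|m'|\le CH^{-5/2},\qquad|m''|\le CH^{-3}.$$
The function equal to $m\phi_0$ in $N_z$ and to $0$ elsewhere belongs to $X_0(t)\subset Y(t)$. We insert it in \eqref{R0}:
\begin{align*}
\int_{N_z}m|\na^2\phi_0|^2\le{}&C\int_{N_z}|\na^2\phi_0|\big(H^{-5/2}|\na\phi_0|+H^{-3}|\phi_0|\big)\\
&+C\int_{N_z}|G_0|\big(H^{-2}|\na\phi_0|+H^{-5/2}|\phi_0|\big).
\end{align*}
Let $I=\|H^{-1}\na^2\phi_0\|_{L^2(N_z)}$, which is finite. By \eqref{poinc} and H\"older's inequality, the first term on the right is at most
$$C\int_{N_z}H^{-3/2}|\na^2\phi_0|^2\le CI^{3/2}\|\na^2\phi_0\|^{1/2},$$
and the second is at most $CI\|G\|$. Since $H\ge c$ where $\vartheta\ne1$, we get
$$I^2\le C\big(I^{3/2}\|G\|^{1/2}+I\|G\|+\|G\|^2\big).$$
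This proves \eqref{S1}.

\medskip
{\em Step 2: $L^4$ estimate.} By \eqref{R0}, $w=\na^\perp\phi_0$ is a weak solution of the Stokes system in $F(t)$ with source $G_0$, and it vanishes on the obstacles. We use the local form of the $H^2$ regularity theorem in $C^{1,1}$ domains \cite{AG}. It says that a weak solution in $\mathcal O\cap D(0,2)$, vanishing on the $C^{1,1}$ graph $\pa\mathcal O$, satisfies
$$\|w\|_{H^2(\mathcal O\cap D(0,3/2))}\le C\big(\|G_0\|_{L^2(\mathcal O\cap D(0,2))}+\|w\|_{H^1(\mathcal O\cap D(0,2))}\big),$$
with $C$ depending only on $\mu$ and on the $C^{1,1}$ bound of the graph.

Let $x\in F(t)$, $r=c_0\bH(x)$, $D=D(x,r)$ and $D'=D(x,2r)$. After dilation by $1/r$, the boundary is still uniformly $C^{1,1}$. The above estimate and Ladyzhenskaya's inequality give
$$\|\na w\|_{L^4(D)}^4\le C\|\na w\|^2\int_{D'}\big(|G_0|^2+\bH^{-2}|\na w|^2+\bH^{-4}|w|^2\big).$$
By Vitali's lemma, $F(t)$ is covered by disks $D$ whose fifths are disjoint. Neighboring disks have comparable radii, so the $D'$ have bounded overlap. Summing, and using \eqref{S1} and \eqref{poinc2}, we get $\|\na w\|_{L^4}^4\le C\|\na w\|^2\|G\|^2$. With \eqref{split}, this is \eqref{S2}.

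\medskip
{\em Step 3: Test functions that are not locked.} Let $\varphi\in\psi+Y(t)$. Across each neck, its polynomials differ by $P_z$. Hence \eqref{fibre} gives
\begin{equation}\label{dbound}
d\le C\|\na^2\varphi\| .
\end{equation}
In each cluster, we select one obstacle: the unbounded wall if the cluster contains it, otherwise a wall if there is one, otherwise any body. If $S^{k_0}$ is the obstacle selected in the cluster of $S^k$, we put $\widetilde P^k=P^k[\varphi]-P^{k_0}[\varphi]$. This is a sum of polynomials $\pm P_z$ along a chain of contacts, so $|\widetilde P^k|\le Csd$ by Proposition \ref{scale}.

The function $\varphi_1=\sum_k\chi^k\widetilde P^k$ is supported in a fixed bounded set, and $\varphi-\varphi_1\in Y(t)$. In $N_z\cap\frac12Q_z$, we have $\varphi_1=\widetilde P^j+\chi^iP_z$ and $|P_z(x)|\le|p_z(x_1)|+CH_z|P_z|$. By \eqref{chi},
$$|\na\varphi_1|+\bH|\na^2\varphi_1|\le C\big(sd+|p_z|/H_z\big)$$
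there. Outside these sets, the left-hand side is at most $Csd$. By Proposition \ref{scale} again,
$$\|\na\varphi_1\|+\|\bH\na^2\varphi_1\|\le Csd .$$
Now \eqref{R0} and \eqref{S1} give $|R(\varphi)|=|R(\varphi_1)|\le Csd\,\|G\|$, and \eqref{S3} follows from \eqref{dbound}. \hfill$\Box$

\section{The no-collision result}\label{sec4}

Let $A>0$ be a constant, to be chosen below, and $\lambda(t):=As(t)^2$. We define
\begin{equation}\label{K}
K(t):=\min_{\phi\in Y(t)}\Big\{\mu\|\na^2\phi\|^2+\frac1{\lambda}\int\rho\,|u-\na^\perp\phi|^2\Big\}.
\end{equation}
From now on, $\phi=\Pi+\phi_0$ is the unique minimizer, and
$$v:=\na^\perp\phi,\qquad e:=u-v,\qquad\cD:=\frac1{\lambda^2}\int\rho|e|^2+\frac\mu\lambda\|\na e\|^2 .$$

\begin{proposition}\label{key}
For a suitable $A$, the function $K$ is locally absolutely continuous on $[t_1,T_*)$, and almost everywhere
\begin{gather}
K\le\mu\|\na u\|^2,\qquad|\dot s|\le Cs\,\cD^{1/2},\label{K1}\\
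\dot K+\tfrac12\cD\le C\|f\|^2+C\big(1+\|\na u\|^2\big)K .\label{K2}
\end{gather}
\end{proposition}

Theorem \ref{th1} follows at once. By \eqref{energy}, \eqref{K2} and Gronwall's lemma, $K$ is bounded and $\cD$ is integrable on $(t_1,T_*)$. By \eqref{K1}, the derivative of $\ln s$ is then square integrable on this bounded interval. This contradicts $s(t)\to0$. So the assumption made at the start of Section \ref{sec2} is untenable, which is point ii). Point i) follows, the global existence being a consequence of the alternative recalled after \eqref{data}.

\medskip
{\bf Proof of the proposition.}

\smallskip
{\em Step 1: Choice of $A$.} The Euler--Lagrange equation of \eqref{K} says that Proposition \ref{stokes} applies to $\phi$, with $G=\rho e/\lambda$. We have, with constants independent of $A$,
\begin{equation}\label{basic}
\|G\|\le C\cD^{1/2},\qquad\|\na e\|\le C(\lambda\cD)^{1/2},\qquad\|\na^2\phi\|\le CK^{1/2}.
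\end{equation}
The stream function of $e$ is $\psi-\phi\in\psi+Y(t)$. Therefore
$$\mu\int\na u:\na e=\mu\|\na e\|^2+\int G\cdot e+R(\psi-\phi)=\lambda\cD+R(\psi-\phi),$$
and \eqref{S3} gives $|R(\psi-\phi)|\le C_1A^{-1/2}\lambda\cD$, with $C_1$ independent of $A$. We fix $A=4C_1^2$, so that
\begin{equation}\label{coerc}
2\mu\int\na u:\na e\ge\lambda\cD .
\end{equation}
It follows that
$$\mu\|\na u\|^2=\mu\|\na v\|^2+2\mu\int\na u:\na e-\mu\|\na e\|^2\ge\mu\|\na v\|^2+\frac1\lambda\int\rho|e|^2=K .$$
Moreover, \eqref{dbound} and \eqref{basic} give $|\dot s|=d\le C\|\na e\|\le Cs\cD^{1/2}$. This proves \eqref{K1}.

\medskip
{\em Step 2: Differentiation of $K$.} Fix $t_0\in[t_1,T_*)$. Let $\mathcal R^k_t$ be the rigid displacement of the $k$-th body between times $t_0$ and $t$, and
$$\Phi_t(x):=x+\sum_{k=1}^N\chi^k(t_0,x)\,(\mathcal R^k_tx-x).$$
The map $t\mapsto\Phi_t-\mathrm{Id}$ is $C^1$ with values in $W^{2,\infty}$, and vanishes at $t_0$. For $t$ close to $t_0$, $\Phi_t$ is thus a diffeomorphism, which sends each $S^k(t_0)$ onto $S^k(t)$. Let $b=\pa_t\Phi_t\circ\Phi_t^{-1}$. The rigid velocities are bounded, so \eqref{chi} gives
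\begin{equation}\label{b}
|b|+\bH|\na b|+\bH^2|\na^2b|\le C\quad\text{in }F(t),
\end{equation}
for $t$ in a neighborhood of $t_0$. The size of this neighborhood depends on $t_0$, but $C$ does not.

We identify $Y(t_0)$ with $Y(t)$ through the map that is the identity on $Y_1$, and the composition with $\Phi_t^{-1}$ on $X_0(t_0)$. After the change of variables $x=\Phi_t(y)$, \eqref{K} becomes the minimization of a quadratic functional on the fixed Hilbert space $Y(t_0)$. Its quadratic part is coercive and $C^1$ in time. Its linear and constant parts are $H^1$ in time, because $\rho(t,\Phi_t)$ does not depend on $t$, and $t\mapsto u(t,\Phi_t)$ is $H^1$ with values in $L^2$. Hence $K$ is $H^1$ near $t_0$, and $\dot K$ is almost everywhere the time derivative of the functional, the minimizer being held fixed in $Y(t_0)$.

In this differentiation, $\Pi$ is constant and $\phi_0$ is transported by $b$. So the derivative of $v$ is $-\na^\perp(b\cdot\na\phi_0)$. As $\rho$ is transported by $u$, we obtain $\dot K=I_1+\dots+I_5$, where $I_1$ is the derivative of $\mu\|\na^2\phi\|^2$ and
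\begin{align*}
I_2&=\frac2\lambda\int\rho\,(\pa_tu+u\cdot\na u)\cdot e,& I_3&=2\int G\cdot\na^\perp(b\cdot\na\phi_0),\\
I_4&=-2\int G\cdot(u\cdot\na v),& I_5&=-\frac{\dot\lambda}{\lambda^2}\int\rho|e|^2 .
\end{align*}

{\em Step 3: Bounds on the five terms.} We have
$$\|\na^2\phi\|^2=\|\na^2\Pi\|^2+2\int\phi_0\,\Delta^2\Pi+\|\na^2\phi_0\|^2 .$$
We differentiate the last term after changing variables, so that no third derivative of $\phi_0$ appears. This gives
$$|I_1|\le C\int|\Delta^2\Pi|\,|b|\,|\na\phi_0|+C\int|\na^2\phi_0|\big(|\na b||\na^2\phi_0|+|\na^2b||\na\phi_0|\big).$$
By \eqref{b}, \eqref{poinc2}, \eqref{split} and \eqref{S1},
$$|I_1|\le C\|\na^2\phi\|\,\|G\|\le CK^{1/2}\cD^{1/2}.$$
Since $e\in V(t)$, it is a test function in \eqref{var}. With \eqref{coerc},
$$I_2=2\int G\cdot f-\frac{2\mu}\lambda\int\na u:\na e\le C\|f\|\,\cD^{1/2}-\cD .$$
By \eqref{b} and \eqref{poinc2},
$$|I_3|\le C\|G\|\,\|\na^2\phi_0\|\le CK^{1/2}\cD^{1/2}.$$
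By Ladyzhenskaya's inequality, \eqref{energy} and \eqref{S2},
$$|I_4|\le2\|G\|\,\|u\|_{L^4}\|\na v\|_{L^4}\le C\|\na u\|^{1/2}K^{1/4}\cD^{3/4}.$$
Finally, both inequalities in \eqref{K1} give
$$|I_5|\le2\frac{|\dot s|}{s}K\le C\|\na u\|\,K^{1/2}\cD^{1/2}.$$
Adding these bounds and using Young's inequality, we get \eqref{K2} near $t_0$, with a constant independent of $t_0$. \hfill$\Box$

\section{The collision result}\label{sec5}

We now prove Theorem \ref{th2}. If $\alpha=1$, every contact point in $\Sigma$ satisfies (c), so Theorem \ref{th1} excludes i). It remains to construct a collision when $\alpha<1$. The H\"older classes are nested, so we may assume $3/4\le\alpha<1$.

We choose the coordinates and the unit of length so that $\Omega\cap(-4,4)^2=(-4,4)\times(0,4)$ and $(-4,4)\times\{0\}\subset\Sigma$. Let $S\subset(-1,1)\times[0,1)$ be a convex body whose boundary is smooth away from the origin, and is given near the origin by
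$$x_2=\gamma_0(x_1):=\begin{cases}x_1^{1+\alpha},&x_1\ge0,\\ |x_1/2|^{1+\alpha},&x_1\le0.\end{cases}$$
For $q=(\xi,h)$, with $|\xi|<1$ and $h>0$ small, we set
$$S_q:=S+q,\qquad\ell:=h^{1/(1+\alpha)}.$$
Let $V_q$ be the space $V(t)$ for this position of the body. Let $w_q$ minimize $\|\na w\|$ among the $w\in V_q$ whose restriction to $S_q$ is a translation with horizontal component $1$. We write $w_q=(1,\kappa(q))$ on $S_q$. Thus $\kappa$ is the vertical velocity at which the sliding body feels no vertical Stokes force.

\begin{proposition}\label{slide}
The function $\kappa$ is smooth. The map $q\mapsto w_q$ is continuous with values in $H^1$, and $C^1$ with values in $L^2$. For $h$ small, uniformly in $\xi$:
\begin{description}
\item[i)] $-C\ell^\alpha\le\kappa(q)\le-c\,\ell^\alpha$.
\item[ii)] There is a rigid field $k_q$, with $|k_q|\le C\ell^{-\alpha}$ on $S_q$, such that
$$\mu\int\na w_q:\na w=\int_{S_q}\rho\,k_q\cdot w,\qquad\forall\,w\in V_q .$$
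\item[iii)] For $2\le\tau<\infty$,
$$\|\pa_\xi w_q\|+h\|\pa_hw_q\|+h^{1-2/\tau}\|\na w_q\|_{L^\tau}\le C_\tau\,\ell^{-\alpha/2}.$$
\end{description}
\end{proposition}

The proof is in the appendix. Fix $\sigma\in(\alpha,1)$, and let $q(t)$ solve
$$\dot\xi=\ell^\sigma,\qquad\dot h=\kappa(q)\,\ell^\sigma,\qquad\xi(0)=0,$$
with $h(0)>0$ small. By i), $-C\ell^\sigma\le\dot\ell\le-c\,\ell^\sigma$. Hence $0\le\xi\le C\ell(0)<1/2$. As $\sigma<1$, $\ell$ reaches $0$ at a finite time $T_*$. At this time the body touches $\pa\Omega$ at a single point, which lies in $\Sigma$.

For $t<T_*$, we set
$$u:=\ell^\sigma w_{q(t)},\qquad f:=\pa_tu+u\cdot\na u+\ell^\sigma k_q\mathbf 1_{S_q}.$$
Then $u=\dot q$ on the body, and \eqref{var} holds by ii). By iii), $u$ has the regularity of a strong solution on $[0,T_*)$. Since $|\dot\xi|+|\dot h|/h\le C\ell^{\sigma-1}$, point iii) also gives
$$\|\pa_tu\|\le C\ell^{2\sigma-1-\alpha/2}.$$
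Using the embedding of $H^1_0(\Omega)$ in $L^8$, and $h\ge\ell^2$, we get
$$\|u\cdot\na u\|\le\ell^{2\sigma}\|w_q\|_{L^8}\|\na w_q\|_{L^{8/3}}\le C\ell^{2\sigma-\alpha}h^{-1/4}\le C\ell^{2\sigma-\alpha-1/2}.$$
The last term in $f$ is bounded by $C\ell^{\sigma-\alpha}$. All three exponents are positive, because $\sigma>\alpha\ge3/4$. So $\|f(t)\|$ is bounded and tends to $0$ as $t\to T_*$. We extend $f$ by zero after $T_*$, and Theorem \ref{th2} is proved.

\appendix
\section*{Appendix: Proof of Proposition \ref{slide}}

We compute the leading order of the dissipation by keeping only vertical derivatives in the variational problem, a method taken from \cite{GH2}. In Steps 1 to 3, the origin is placed at $(\xi,0)$, $H=h+\gamma_0(x_1)$, and $a>0$ is a small fixed number.

\medskip
{\em Step 1: Extension of rigid fields.} Let $U_0,U_1,U_2$ be fixed real numbers, and let $P$ be one of the polynomials
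$$hU_0+\ell^\alpha U_2\,x_1-U_1x_2,\qquad|x|^2/2 .$$
The first gives the translation $(U_1,\ell^\alpha U_2)$, the second a rotation. Let $p=P(x_1,H)$ and $n=H\,\pa_2P(x_1,H)$. For $|x_1|<a$ and $0<x_2<H$, we set
$$\Psi=p\,(3\theta^2-2\theta^3)+n\,(\theta^3-\theta^2),\qquad\theta=x_2/H .$$
This function agrees to first order with $0$ on the wall, and with $P$ on the body. Being cubic in $x_2$, it minimizes $\int_0^H|\pa_2^2\Psi|^2dx_2$ under these conditions, and
$$\int_0^H|\pa_2^2\Psi|^2dx_2=\frac{12\,(p-n/2)^2+n^2}{H^3}.$$

Let $r=\ell+|x_1|$, so that $H$ is comparable to $r^{1+\alpha}$. The functions $H,p,n$ are $O(H)$, their first derivatives are $O(r^\alpha)$, and their second derivatives are $O(|x_1|^{\alpha-1})$. Hence
$$|\pa_2^2\Psi|\le C/H,\qquad|\pa_1\pa_2\Psi|\le C/r,\qquad|\pa_1^2\Psi|\le C|x_1|^{\alpha-1}.$$
As $\alpha>1/2$, the last two derivatives are bounded in $L^2$ of the gap, uniformly in $h$. Outside $\{|x_1|<a/2\}$, the body is uniformly far from the wall, and we glue $\Psi$ to a cut-off of $P$ at a bounded cost. We obtain $w\in V_q$, equal to $\na^\perp P$ on $S_q$, with
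\begin{equation}\tag{A.1}\label{A1}
\|\na w\|^2=\int_{-a}^a\frac{12\,(p-n/2)^2+n^2}{H^3}\,dx_1+O(1)\le C\ell^{-\alpha}.
\end{equation}

{\em Step 2: The sign of $\kappa$.} Let $\cE_q(U_1,U_2)$ be the minimum of $\ell^\alpha\|\na w\|^2$ over the $w\in V_q$ equal to $(U_1,\ell^\alpha U_2)$ on $S_q$. It is a quadratic form. The stream function of any such $w$, normalized to vanish on $\Sigma$, equals the first polynomial of Step 1 on $S_q$, for some $U_0$. The minimality of the cubic gives a lower bound on $\cE_q$, and \eqref{A1} gives an upper bound. We substitute $x_1=\ell y$ and set $\cH(y)=1+\gamma_0(y)$. The two bounds show that, as $h\to0$ and uniformly in $\xi$, $\cE_q(U_1,U_2)$ tends to
$$\cE(U_1,U_2):=\min_{U_0\in\R}\int_\R\Big(\frac{12\,(U_0+U_2\,y-U_1\cH/2)^2}{\cH^3}+\frac{U_1^2}{\cH}\Big)dy .$$
All the integrals involved converge. By polarization, the coefficients of $\cE_q$ tend to those of $\cE$. Now $\ell^{-\alpha}\kappa(q)$ is the minimizer of $\cE_q(1,\cdot)$. Hence $\|\na w_q\|^2\le C\ell^{-\alpha}$, and
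$$\ell^{-\alpha}\kappa(q)\longrightarrow\frac{\operatorname{Cov}(y,\cH)}{2\operatorname{Var}(y)},$$
where the covariance and variance refer to the probability measure proportional to $\cH^{-3}dy$.

Under this measure, $y$ has the law of $\varepsilon\bar y$, with $\varepsilon$ and $\bar y$ independent. Here $\bar y>0$ has density proportional to $(1+\bar y^{1+\alpha})^{-3}$, and $\varepsilon$ equals $1$ with probability $1/3$ and $-2$ with probability $2/3$. Moreover $\cH=1+\bar y^{1+\alpha}$. The mean of $\varepsilon$ is $-1$, so
$$\operatorname{Cov}(y,\cH)=-\operatorname{Cov}(\bar y,\bar y^{1+\alpha})<0,$$
because $\bar y^{1+\alpha}$ is a strictly increasing function of $\bar y$. This proves i).

\medskip
{\em Step 3: Force and torque.} By minimality, the form $w\mapsto\mu\int\na w_q:\na w$ vanishes on the $w\in V_q$ whose restriction to $S_q$ is a vertical translation, possibly zero. So it depends only on $w|_{S_q}$. Its values at $w_q$ and at the extension of the rotation built in Step 1 are $O(\ell^{-\alpha})$, by \eqref{A1} and the Cauchy--Schwarz inequality. It thus defines a linear form of norm $O(\ell^{-\alpha})$ on rigid fields. Representing it in $L^2(S_q,\rho\,dx)$ gives ii).

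\medskip
{\em Step 4: Dependence on $q$.} Let $\beta\in C^\infty_c((-4,4)^2)$ equal $1$ on $[-3,3]^2$, and let $\zeta$ be as in Section \ref{sec3}. For $q'=(\xi',h')$ close to $q$, we set
$$\Phi_{q'}=\mathrm{Id}+(\xi'-\xi)\,b_1+(h'-h)\,b_2,\qquad b_1=(\beta,0),\quad b_2=\big(0,\beta\,\zeta(x_2/h)\big).$$
This diffeomorphism preserves the walls and translates $S_q$ onto $S_{q'}$. Composition with $\Phi_{q'}$ therefore identifies the affine spaces of stream functions over which $w_{q'}$ and $w_q$ are minimizers. The Dirichlet integral at $q'$ becomes a coercive form $\mathfrak a_{q'}$ on a fixed space, depending smoothly on $q'$. So its minimizer $\phi_{q'}$ is smooth in $q'$ with values in $H^2$. As $w_{q'}=\na^\perp(\phi_{q'}\circ\Phi_{q'}^{-1})$, this gives the stated regularity of $\kappa$ and $w_q$.

We have $|\na b_2|\le C/h$. Moreover $|\na^2b_2|\le C/h^2$ in the strip $(-4,4)\times(0,h)$, and $|\na^2b_2|\le C$ outside it. In this strip, Poincar\'e's inequality bounds the $L^2$ norm of any $w\in V_q$ by $h\|\na w\|$. Hence, at $q'=q$, the forms $\pa_{\xi'}\mathfrak a$ and $h\,\pa_{h'}\mathfrak a$ are bounded uniformly in $q$. Differentiating the Euler--Lagrange equation, we get
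$$\|\pa_{\xi'}\phi\|_{H^2}+h\|\pa_{h'}\phi\|_{H^2}\le C\|\na w_q\| .$$
Since $\pa_\xi w_q=\na^\perp(\pa_{\xi'}\phi-b_1\cdot\na\phi_q)$ and $\pa_hw_q=\na^\perp(\pa_{h'}\phi-b_2\cdot\na\phi_q)$, the first two bounds in iii) follow.

\medskip
{\em Step 5: $L^\tau$ bound.} The field $w_q$ solves the homogeneous Stokes system in the fluid, and is constant on each obstacle. A disk of radius $h/4$ meets at most one obstacle. After dilation by $1/h$, the boundaries are uniformly $C^{1,\alpha}$. We subtract a constant from $w_q$ and apply the local form of the $W^{1,\tau}$ estimate for the Stokes system in $C^1$ domains \cite{GSS}. With Poincar\'e's inequality, it reads
$$\|\na w_q\|_{L^\tau(D(x,h/16))}\le C_\tau\,h^{2/\tau-1}\|\na w_q\|_{L^2(D(x,h/4))}.$$
We raise this to the power $\tau\ge2$ and sum over a covering with bounded overlap. This gives $\|\na w_q\|_{L^\tau}\le C_\tau h^{2/\tau-1}\|\na w_q\|$, and completes the proof of iii). \hfill$\Box$

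\end{document}
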